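\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\renewcommand{\epsilon}{\varepsilon}
\numberwithin{equation}{section}
\allowdisplaybreaks[2]

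\title[Van der Waerden's conjecture, uniformly in the degree]{Van der Waerden's conjecture,\break uniformly in the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $f$ be a random monic integer polynomial of degree $n\ge3$ with coefficients in $[-H,H]$. We prove that its Galois group differs from $S_n$ with probability at most $C/H$, where $C$ is absolute. No relation between $n$ and $H$ is assumed. More generally, for every $k$ and all $n\ge n_0(k)$, outside an event of probability $O_k(H^{-k})$ the polynomial is the product of a factor of degree less than $k$ and an irreducible factor with full symmetric group. The exponent $k$ is best possible. When a nonzero constant term and boundedly many other coefficients are prescribed, we deduce that the exceptional probability is asymptotic to $\sqrt{6/\pi}\,/(H\sqrt n)$ as $n\to\infty$, uniformly for $H\ge n^{\epsilon}$.

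The proof uses a sieve of arbitrary order whose only input is a bound for Gowers norms of factorization functions over $\F_p$. We obtain such bounds with exponential decay in the degree, using the Gauss sum of the trace form and a weak Lefschetz argument on a linear space of polynomials with many double roots.
\end{abstract}
\maketitle

\section{Introduction}

Bhargava's proof of van der Waerden's conjecture shows that a random
monic integer polynomial of degree $n\ge3$ and height at most $H$
fails to have Galois group $S_n$ with probability $O_n(1/H)$
\cite{Bhargava}. O'Dorney proved that this order of magnitude persists
when a nonzero constant term, and under suitable conditions many other
coefficients, are prescribed \cite{ODorney}. For irreducible
polynomials, Anderson, Chow, Dietmann, Hokken, Koymans, Lemke Oliver,
Sawin and Shusterman obtained a further power saving when $n\ge40$
\cite{Eight}. Ben-Porath reached $O_n(H^{1-\lfloor n/2\rfloor})$ for
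$n\ge6$ by means of the uniform Bombieri--Lang theorem
\cite{BenPorath}. In all these results the degree is fixed.

Much less precise information is available when the degree is allowed
to grow. Gallagher's large sieve gives a bound of the shape
$n^{O(1)}H^{-1/2}\log H$; see \cite{Gallagher,BSG}. Bary-Soroker and
Goldgraber proved that the exceptional probability tends to zero
whenever $n$ and $H$ both tend to infinity \cite{BSG}. Their work
builds on that of Bary-Soroker, Koukoulopoulos and Kozma \cite{BKK},
which leaves only $A_n$ and $S_n$ as likely groups in large degree.
For bounded coefficients the alternating group has recently been
treated by Blachar, Breuillard and Kozma \cite{BBK}.

We determine the order of the exceptional probability for all $n$ and
$H$ simultaneously. We also show that, to any prescribed order in
$1/H$, it is accounted for by factors of bounded degree.

\subsection{The model and the main results}
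Let $H\ge1$ be an integer, put $N=2H+1$, and write
\begin{equation}\label{eq:model}
 f(x)=x^n+a_{n-1}x^{n-1}+\cdots+a_1x+a_0,
\end{equation}
where the $a_i$ are independent and uniform on $\Z\cap[-H,H]$. Let
$G_f$ be the Galois group of $f$ over $\Q$. The event $G_f\ne S_n$
includes all reducible polynomials. Implied constants never depend on
$n$ or $H$.

\begin{theorem}\label{thm:uniform}
There is an absolute constant $C$ such that, for all $n\ge3$ and all
$H\ge1$,
\[
 \frac1{2H+1}\le\Pr(G_f\ne S_n)\le\frac CH.
\]
\end{theorem}

The lower bound is the probability that $a_0=0$. In large degree the
upper bound is the case $k=1$ of the next theorem.

\begin{definition}\label{def:generic}
A monic polynomial $f\in\Z[x]$ is \emph{$k$-generic} if $f=gh$ with
$g,h\in\Z[x]$ monic, $\deg g<k$, and $h$ irreducible with Galois group
$S_{\deg h}$.
\end{definition}

\begin{theorem}\label{thm:main}
For every $k\ge1$ there is $n_0(k)$ such that, for all $n\ge n_0(k)$
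and all $H\ge1$,
\begin{equation}\label{eq:main}
 \Pr(f\text{ is not $k$-generic})\asymp_k H^{-k}.
\end{equation}
\end{theorem}

Here the lower bound comes from the multiples of $x^k$.

\begin{corollary}\label{cor:strong}
The following estimates hold for all $H\ge1$.
\begin{enumerate}[(a)]
\item For $n\ge n_0(k)$, the probability that $f$ is irreducible and
$G_f\ne S_n$ is $O_k(H^{-k})$.
\item For $n$ larger than an absolute constant,
\[
 \Pr(G_f\ne S_n)=\frac1{2H+1}
       +O\left(\frac1{H\sqrt n}+\frac1{H^2}\right).
\]
\end{enumerate}
\end{corollary}

We next prescribe coefficients. For $J\subseteq\{0,\ldots,n-1\}$ and
integers $b_i\in[-H,H]$ with $i\in J$, let $\Pr_J$ denote probability
conditional on $a_i=b_i$ for all $i\in J$. The positions and the
values may vary with $n$ and $H$.

\begin{theorem}\label{thm:prescribed}
Fix $m,k\ge1$. Suppose that $|J|\le m$, $0\in J$ and $b_0\ne0$. For
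$n\ge n_0(m,k)$,
\begin{equation}\label{eq:prescribed}
 \Pr\nolimits_J(G_f\ne S_n)
 =\frac{\sqrt{6/\pi}+o(1)}{\sqrt{nH(H+1)}}
   +O_{m,k}\left(\frac1{H^2\sqrt n}+\frac1{H^k}\right),
\end{equation}
where $o(1)\to0$ as $n\to\infty$, uniformly in $H$, $J$ and the $b_i$.
In particular, for fixed $\epsilon>0$,
\[
 \Pr\nolimits_J(G_f\ne S_n)\sim\frac{\sqrt{6/\pi}}{H\sqrt n}
 \qquad(n\to\infty,\ H\ge n^\epsilon).
\]
\end{theorem}

The case $J=\{0\}$ is the family of \cite[Theorem~1.1]{ODorney}, where
the order $1/H$ is obtained with constants depending on $n$ and $b_0$.

\subsection{The method and its range}
A polynomial which is not $k$-generic has a divisor of small degree,
or has no large factor whose group contains the alternating group, or
has a large factor with square discriminant.
Section~\ref{sec:small} deals with the first possibility. Each of the
others biases the factorization of $f$ modulo many primes. To save an
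arbitrary power of $H$ we take a high moment of this bias, which
involves moduli far larger than $H$. Repeated differencing reduces
the moment to a Gowers norm modulo one prime
(Section~\ref{sec:sieve}).

The differencing is the $q$-analogue of van der Corput's method,
iterated as in Graham and Ringrose \cite{GR}. It was combined with the
square and power sieves by Pierce and by Heath-Brown and Pierce
\cite{HBP}. The idea of using it to pass from square discriminants to
correlations of the M\"obius function over $\F_p$ is due to the authors
of \cite{Eight}, who use one differencing step with $n$ fixed.

Uniformity in $n$ raises two further problems. First, the sieving
primes may be much smaller than the degree, so the finite-field
estimates must lose at most $C^n$ and must hold in small
characteristic. Sections~\ref{sec:correlations} and~\ref{sec:gowers}
prove the estimates we need. Sawin and Shusterman proved Chowla's
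conjecture over $\F_q$ when $q$ is a sufficiently large power of its
characteristic \cite{SS}, which excludes prime fields; see \cite{GWX}
for related problems over a fixed large finite field. Second, a
nonzero discriminant may be large enough to be divisible by every
sieving prime. Section~\ref{sec:repeated} shows that this is rare.

Two earlier theorems on Galois groups enter the proof. We use
\cite{Bhargava} for the finitely many degrees below $n_0(1)$, and
\cite{BKK} for groups not containing the alternating group when $n$
exceeds a large power of $H$. The Bombieri--Lang theorem is not used.
For a fixed degree, Corollary~\ref{cor:strong}(a) is weaker than
\cite{BenPorath}, and for a fixed height its bound does not tend to
zero with $n$. Its content is the uniformity in both parameters.

\section{Divisors of small degree}\label{sec:small}

Let $M$ denote Mahler measure, and let $\|\theta\|$ be the distance
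from $\theta$ to $\Z$. Every root of $f$ has modulus at most $H+1$,
and every monic divisor $g$ satisfies $M(g)\le M(f)\le N\sqrt n$. If
$a$ is uniform on $N\ge3$ consecutive integers, then
\begin{equation}\label{eq:char}
 |\E e^{2\pi ia\theta}|\le
 \begin{cases}
  \exp(-cN^2\|\theta\|^2),&N\|\theta\|\le1,\\
  (2N\|\theta\|)^{-1},&N\|\theta\|>1,
 \end{cases}
\end{equation}
with $c>0$ absolute. By Fourier inversion, a sum of $s$ independent
copies of $a$ takes each value with probability $O(1/(N\sqrt s))$.

\begin{lemma}\label{lem:bounded}
Fix $j\ge1$ and $m\ge0$, and let $|J|\le m$ and $n\ge n_0(j,m)$. Then
\begin{equation}\label{eq:bounded}
 \sum_g\Pr\nolimits_J(g\mid f)\ll_{j,m}N^{-j}n^{-1/2},
\end{equation}
where $g$ runs over monic integer polynomials of degree $j$ with
$g(0)\ne0$. Those $g$ having a root of modulus at least $6$ contribute
$O_{j,m}(N^{-j}2^{-n/2})$. Moreover, if no coefficient is prescribed,
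$f$ has a monic divisor of degree $j$ with probability $O_j(N^{-j})$.
\end{lemma}
\begin{proof}
Since $g(0)\ne0$, any $j$ consecutive powers of $x$ are linearly
independent modulo $g$. Let $\alpha$ be a root of $g$ of largest
modulus $R$, and suppose first that $6\le R\le H+1$. If $f(\alpha)=0$
and $a_n=1$, then
\[
 \Bigl|\sum_{l\ge i}a_l\alpha^{l-i}\Bigr|
 =\Bigl|\sum_{l<i}a_l\alpha^{l-i}\Bigr|\le\frac H{R-1}.
\]
Given the higher coefficients, this leaves at most $3N/R$ values for
$a_i$. Among the lowest $j(m+1)$ positions there are $j$ consecutive
free ones, and their coefficients are determined by all the others.
Hence
\[
 \Pr\nolimits_J(g\mid f)\le N^{-j}(3/R)^{n-j(m+1)-m}.
\]
There are $O_j(R^{j^2})$ polynomials $g$ with all roots of modulus at
most $2R$. A dyadic sum proves the second assertion.

There remain $O_j(1)$ polynomials $g$. For each of them, choose
$s\gg_{j,m}n$ disjoint blocks of $j$ consecutive free positions, and
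fix the other coefficients. Order $\Z[x]/(g)\simeq\Z^j$
lexicographically. The contribution of each block is uniform on a
chain of $N^j$ elements, and the choices for which $g\mid f$ form an
antichain in the product of these chains. A largest antichain in a
product of chains is a middle level \cite{dBTK}, and this has density
$O(N^{-j}s^{-1/2})$ by the remark after \eqref{eq:char}. This proves
\eqref{eq:bounded}.

For the last assertion, write the divisor as $x^vg$ with $g(0)\ne0$.
The event $x^v\mid f$ has probability $N^{-v}$. Conditionally on it,
apply \eqref{eq:bounded} to $f/x^v$ if $v<j$.
\end{proof}

The next lemma is a weak form of a theorem of Dubickas and Konyagin
\cite{DK}.

\begin{lemma}\label{lem:Mahler}
For $T\ge1$, at most $(CT^3)^j$ monic integer polynomials of degree
$j$ have Mahler measure at most $T$. The constant $C$ is absolute.
\end{lemma}
\begin{proof}
Partition $\C$ into cells. The disk $|z|<e^{1/j}$ is one cell, of
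weight $0$. For $w\ge1$, cut the annulus
$e^{w/j}\le|z|<e^{(w+1)/j}$ into $O(je^{2w})$ cells of weight $w$, each
of diameter at most $e^{-w}/j$ in the coordinate $\log z$. Points
$z,z'$ in one cell satisfy $|z^i-z'^i|\le6$ for $1\le i\le j$.

The roots of a polynomial being counted determine a multiset of $j$
cells of total weight at most $j\log T$. The number of such multisets
is at most
\[
 2^jT^{3j}\prod_{\text{cells}}\bigl(1-\tfrac12e^{-3w}\bigr)^{-1}
 \le T^{3j}e^{O(j)}.
\]
Two polynomials with the same multiset have $i$th power sums differing
by at most $6j$. By Newton's identities, once the first $i-1$
elementary symmetric functions are chosen, the $i$th has at most
$7j/i$ possible values. Finally $\prod_{i\le j}(7j/i)\le(7e)^j$.
\end{proof}

To reach degrees proportional to $n$, we vary a sparse set of
coefficients. Related uses of Mahler measure appear in
\cite{Konyagin,BV}.

\begin{proposition}\label{prop:medium}
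Fix $k,B\ge1$. There is $\delta_0=\delta_0(B)>0$ such that, if $n$ and
$N$ are large in terms of $k,B$ and $n\le N^B$, then $f$ has an
irreducible factor of degree in $[2k,\delta_0n]$ with probability
$O(N^{-k})$.
\end{proposition}
\begin{proof}
Let $g$ be monic and irreducible of degree $j\in[2k,\delta_0n]$.
Always $\Pr(g\mid f)\le N^{-j}$. By Lemma~\ref{lem:Mahler}, those $g$
with $M(g)\le N^{1/12}$ contribute at most
$\sum_{j\ge2k}N^{-j/2}\ll N^{-k}$.

Suppose $M(g)>N^{1/12}$, and let $\alpha$ be a root of $g$. Fix a
power of two $b\ge12+6B$, so that $M(g)^b>N\sqrt n$. For $u$ a power
of two, put $e(u)=[\Q(\alpha):\Q(\alpha^u)]\le j$. When $u$ is
doubled, $u/e(u)$ is unchanged or doubled. We may therefore choose $u$
with $u=be$, where $e=e(u)$. If $\delta_0\le1/b$, then $u\le n$.

The minimal polynomial of $\alpha^u$ has Mahler measure
$M(g)^{u/e}>N\sqrt n$. Thus $\alpha^u$ is not a root of a nonzero
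integer polynomial of degree less than $n$ with coefficients bounded
by $N$. Also $1,\alpha,\ldots,\alpha^{e-1}$ are independent over
$\Q(\alpha^u)$. It follows that $f(\alpha)=0$ determines the
coefficients
\[
 a_{i+ul},\qquad 0\le i<e,\quad 0\le l<\lfloor n/u\rfloor,
\]
in terms of the others. Hence $\Pr(g\mid f)\le N^{-n/(2b)}$. Only
polynomials with $M(g)\le N\sqrt n$ can divide $f$, and by
Lemma~\ref{lem:Mahler} they number at most $N^{O_B(\delta_0n)}$. For
small $\delta_0$ their total contribution is at most
$N^{-n/(4b)}\le N^{-k}$.
\end{proof}

\section{Correlations of the discriminant character}\label{sec:correlations}

Let $p$ be an odd prime, and let $\chi$ denote the quadratic character
of a finite field of characteristic $p$. Let $V$ be the space of
binary forms of degree $n$, identified with polynomials of degree at
most $n$, and let $\Delta$ be the discriminant on $V$. Then
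$\chi(\Delta(f))=\chi(\disc f)$ if $\deg f\in\{n-1,n\}$, and
$\Delta(f)=0$ otherwise.

\begin{proposition}\label{prop:correlation}
Let $h_1,\ldots,h_K\in V(\F_p)$ be distinct, let $n\ge6K$, and put
$\kappa=\lfloor n/(6K)\rfloor$. With $C$ absolute,
\begin{equation}\label{eq:correlation}
 \Bigl|\E_{f\in V(\F_p)}\prod_{i=1}^K\chi(\Delta(f+h_i))\Bigr|
 \le C^{Kn}p^{-\kappa/2}.
\end{equation}
\end{proposition}

Write $S_\nu$ for the sum of the same product over $V(\F_{p^\nu})$.
We bound separately the number and the size of the Frobenius
eigenvalues occurring in $S_\nu$.

\begin{lemma}\label{lem:eigenvalues}
There are at most $C^{Kn}$ complex numbers $\gamma$, with signs, such
that $S_\nu=\sum\pm\gamma^\nu$ for all $\nu\ge1$.
\end{lemma}
\begin{proof}
Split the sum into $2^K$ parts according as each $f+h_i$ has degree
$n$ or $n-1$. Let $\phi=f+h_i$ have degree $e$ and leading coefficient
$a$. Introduce a scalar $y$ and polynomials $A,B,g,u,v$ satisfying
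\begin{equation}\label{eq:system}
 ay=1,\qquad A\phi+B\phi'=1,\qquad g^2\phi'=u\phi+v,
\end{equation}
where $\deg A\le e-2$, $\deg u\le2e-3$, and $B,g,v$ have degree less
than $e$. There is no solution unless $\phi$ is squarefree, and then
there is exactly one for each $g$. In that case the coefficient
$v_{e-1}$ of $v$ satisfies
\[
 yv_{e-1}=\sum_{\phi(\alpha)=0}\frac{v(\alpha)}{\phi'(\alpha)}
         =\sum_{\phi(\alpha)=0}g(\alpha)^2.
\]
This is the trace form of $\F_{p^\nu}[x]/(\phi)$, whose determinant is
$\disc\phi$ up to a nonzero square. Let $\psi_\nu$ be a fixed
nontrivial additive character of $\F_p$ composed with the trace, and
let $\mathfrak g_\nu$ be its quadratic Gauss sum. The sum of
$\psi_\nu(yv_{e-1})$ over the solutions of \eqref{eq:system} is then
$\chi(\disc\phi)\mathfrak g_\nu^e$.

Do this for every $i$. Up to a fixed power of
$\mathfrak g_\nu=-(-\mathfrak g_1)^\nu$, each part of $S_\nu$ becomes
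an exponential sum with quadratic phase, on a variety given by $O(Kn)$
equations of degree at most three in $O(Kn)$ variables. Katz's bound
for the total compactly supported Betti number of such a sum is
exponential in the number of variables plus the number of equations,
with a base depending only on the degrees \cite[Theorem~12]{Katz}. The
trace formula completes the proof.
\end{proof}

We now work over $\overline{\F}_p$, with coefficients in
$\overline{\Q}_2$. Let $U\subset V$ be the complement of the zeros of
$\prod_i\Delta(f+h_i)$, and let $\cF$ be the quadratic Kummer sheaf of
this product. Embed $V$ in $X=\PP^{n+1}$, with homogeneous coordinates
$(f,t)$, and put
\[
 j:U\hookrightarrow X,\qquad \cK=Rj_*\cF.
\]
The next lemma says that each double root of a form on the hyperplane
$t=0$ removes one degree from the stalk of $\cK$.

\begin{lemma}\label{lem:stalk}
Let $f_0\in V$ be nonzero, and suppose that its multiple roots in
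$\PP^1$ have total multiplicity at most $n/K$. Suppose that at least
$\kappa$ of them are double roots at which no $h_i-h_1$ with $i\ne1$
vanishes. Then the stalk of $\cK$ at $(f_0,0)$ has no cohomology in
degrees less than $\kappa$.
\end{lemma}
\begin{proof}
By smooth base change we may work on the cone $V\times\A^1$. Since
$\Delta$ has even degree, $\cF$ becomes the Kummer sheaf of
$\prod_i\Delta(f+th_i)$ on the locus where this product and $t$ are
nonzero. After a linear substitution in all the forms, assume that
$f_0$ has no root at infinity. Let $\rho_l$ be its multiple roots and
$e_l$ their multiplicities.

Let $X'$ parametrize $(f,t)$ together with monic divisors $W_{il}$ of
$f+th_i$ of degree $e_l$, for all $i,l$. By Hensel's lemma,
$X'\to V\times\A^1$ is \'etale at the point over $(f_0,0)$ where
$W_{il}=(x-\rho_l)^{e_l}$. Near that point, $\Delta(f+th_i)$ is a unit
times $\prod_l\disc W_{il}$, and units are \'etale locally squares.

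For each $l$, let $Z_l$ be the scheme of tuples
$(t,R,W_{1l},\ldots,W_{Kl})$ such that $\deg R<Ke_l$ and each $W_{il}$
is a monic divisor of $R+th_i$ of degree $e_l$. Let $\cF_l$ be the
Kummer sheaf of $\prod_i\disc W_{il}$, on the open subset of $Z_l$
where this product and $t$ are nonzero. Taking $R$ to be the remainder
of $f$ modulo $\prod_iW_{il}$ defines a map from $X'$ to the fibre
product of the $Z_l$ over the $t$-line. Near our point, the moduli for
different $l$ are coprime and their total degree is at most $n$. By
the Chinese remainder theorem the map is there an affine-space bundle,
and so is smooth. Locally, $U$ and $\cF$ are the pullbacks of the
product of the open subsets and of $\boxtimes_l\cF_l$.

Let $M_l$ be the geometric Milnor fibre of $t:Z_l\to\A^1$ at the image
of our point, and let $M_l^\circ$ be the open part on which $\cF_l$ is
defined. Exterior products commute with direct images over a field
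\cite[\S4.2.7]{BBD} and with nearby cycles
\cite[Th\'eor\`eme~4.7]{Illusie}. The stalk in question is therefore
\begin{equation}\label{eq:Kunneth}
 R\Gamma\Bigl(I,\ \bigotimes_lR\Gamma(M_l^\circ,\cF_l)\Bigr),
\end{equation}
where $I$ is the inertia group at $t=0$. Every tensor factor lies in
nonnegative degrees. It suffices to show that
$H^0(M_l^\circ,\cF_l)=0$ for each of the specified double roots.

The smoothness argument above, applied to the single root $\rho_l$,
shows that $Z_l$ is smooth over the $t$-line at our point. Thus $M_l$
is connected and normal, and $M_l^\circ$ is connected. We need only
check that the rank-one sheaf $\cF_l$ is nontrivial on it. Pull back
to the plane $f=f_0+y$, with scalar coordinates $y,t$. There
$\disc W_{il}$ vanishes at the origin, and its linear part is a
nonzero multiple of $y+th_i(\rho_l)$. Its zero locus is a smooth
branch $y=y_i(t)$, and $y_1\ne y_i$ for $i\ne1$. On the Milnor fibre
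of the plane, $\prod_i\disc W_{il}$ consequently has a simple zero at
$y_1(t)$. The Kummer sheaf is ramified there, and hence is nontrivial.
\end{proof}

\begin{lemma}\label{lem:vanishing}
We have $H^i(U,\cF)=0$ for $i<\kappa$.
\end{lemma}
\begin{proof}
Choose distinct $\rho_1,\ldots,\rho_{2\kappa}\in\overline{\F}_p$ at
which no $h_i-h_1$ with $i\ne1$ vanishes. Consider the linear subspace
\[
 Y=\Bigl\{(f,0):\prod_l(x-\rho_l)^2\text{ divides }f\Bigr\}\subset X,
 \qquad\dim Y=n-4\kappa\ge\kappa.
\]
Since $j$ is an affine open immersion, $\cK[n+1]$ is perverse. We use
the following form of weak Lefschetz \cite[\S4.1]{BBD}. If a complex
$\mathcal L$ on $\PP^s$ satisfies $\mathcal L[s]\in{}^pD^{\ge0}$ and
$P$ is any hyperplane, then $\mathcal L|_P[s-1]\in{}^pD^{\ge0}$, and
$H^i(\PP^s,\mathcal L)\to H^i(P,\mathcal L|_P)$ is injective for
$i<s$. Passing from $X$ to $Y$ one hyperplane at a time gives
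\begin{equation}\label{eq:Lefschetz}
 \cK|_Y[\dim Y]\in{}^pD^{\ge0},\qquad
 H^i(U,\cF)\hookrightarrow H^i(Y,\cK|_Y)\quad(i<\kappa).
\end{equation}

Let $Z\subset Y$ be the closed set of forms with at most $n-3\kappa$
distinct roots. Such a form has at most $n-5\kappa$ distinct roots
other than the $\rho_l$, so $\dim Z\le\dim Y-\kappa$. Exceptional
pullback to $Z$ preserves ${}^pD^{\ge0}$, and objects of
${}^pD^{\ge0}(Z)$ lie in ordinary degrees at least $-\dim Z$. Hence
$H^i_Z(Y,\cK|_Y)=0$ for $i<\kappa$, and in these degrees
$H^i(Y,\cK|_Y)$ injects into $H^i(Y\setminus Z,\cK|_Y)$.

A form in $Y\setminus Z$ has root multiplicities $e$ with
$\sum(e-1)<3\kappa$. Its multiple roots thus have total multiplicity
less than $6\kappa\le n/K$, and more than $\kappa$ of the $\rho_l$ are
exactly double. By Lemma~\ref{lem:stalk}, the restriction of $\cK$ to
$Y\setminus Z$ lies in degrees at least $\kappa$. So does its
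cohomology, and the lemma follows from \eqref{eq:Lefschetz}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:correlation}]
By Lemma~\ref{lem:vanishing} and Poincar\'e duality,
$H^i_c(U,\cF)=0$ for $i>2(n+1)-\kappa$. Deligne's theorem
\cite{Deligne} shows that $S_\nu/p^{\nu(n+1-\kappa/2)}$ is bounded as
$\nu\to\infty$. In Lemma~\ref{lem:eigenvalues}, cancel equal terms of
opposite sign. Considering the poles of $\sum_\nu S_\nu T^\nu$, we see
that every remaining $\gamma$ has modulus at most $p^{n+1-\kappa/2}$.
Now take $\nu=1$.
\end{proof}

\section{Gowers norms of factorization functions}\label{sec:gowers}

Fix $d\ge2$ and put $K=2^d$. For a real function $F$ on a finite affine
space over $\F_p$, its Gowers norm is defined by
\[
 \|F\|_{U^d}^K=\E_{f,h_1,\ldots,h_d}
       \prod_{\omega\in\{0,1\}^d}F(f+\omega\cdot h),
\]
where the $h_l$ run over the translations of the space. We use the
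standard properties in \cite[\S11.1]{TV}. This is a norm, it is at
least $|\E F|$, and its extension to complex functions is unchanged by
multiplication by an additive character. The Gowers--Cauchy--Schwarz
inequality bounds $|\E\prod_\omega F_\omega(f+\omega\cdot h)|$ by
$\prod_\omega\|F_\omega\|_{U^d}$.

The indicator of an affine subspace $W$ of codimension $s$ is an
average of unimodular multiples of characters. A proportion
$p^{-(d+1)s}$ of all cubes lie in $W$, and $d+1\le K$. Therefore
\begin{equation}\label{eq:restriction}
 \|F\one_W\|_{U^d}\le\min\bigl(\|F\|_{U^d},\|F|_W\|_{U^d}\bigr),
 \qquad \|F|_W\|_{U^d}\le p^s\|F\|_{U^d}.
\end{equation}

Let $\cM_n$ be the affine space of monic polynomials of degree $n$ over
$\F_p$. Write $\mu_n$, $\Lambda_n$ and $1_n$ for the restrictions to
$\cM_n$ of the M\"obius function, the von Mangoldt function and the
constant function, and write $*$ for Dirichlet convolution. For
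$D<n/2$ and $\ell=n-D$, define on $\cM_n$
\begin{equation}\label{eq:theta}
 \theta_D(f)=\frac{p^\ell}{\pi_p(\ell)}\,
   \one_{f\text{ has an irreducible factor of degree }\ell},
\end{equation}
where $\pi_p(\ell)$ counts the irreducible members of $\cM_\ell$. For
large $n$ we have $0\le\theta_D\le2n$. The factor in
\eqref{eq:theta} is unique and its cofactor is an arbitrary member of
$\cM_D$. Hence, for monic $g$,
\begin{equation}\label{eq:typeI}
 \E_f(\theta_D(f)-1)\one_{g\mid f}=0\qquad(\deg g\le D).
\end{equation}

\begin{proposition}\label{prop:gowers}
Fix $0<\delta\le1/(4K)$. There are $c,C>0$, depending only on
$d,\delta$, such that for $n\ge n_0(d,\delta)$, every odd prime $p$,
and every integer $D\in[\delta n,2\delta n]$,
\[
 \|\mu_n\|_{U^d}\le C^np^{-cn},\qquad
 \|\theta_D-1\|_{U^d}\le C^np^{-cn}.
\]
\end{proposition}
\begin{proof}
Call a quantity \emph{negligible} if it has a bound of the stated form.
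This property is preserved by multiplication by $C^n$ and by taking
$K$th roots. The constant $C$ may change from line to line.

The $K$ forms $\omega\cdot h$ are distinct for all but a proportion
$K^2p^{-n-1}$ of $h\in V(\F_p)^d$. By
Proposition~\ref{prop:correlation}, the norm of $\chi\circ\Delta$ on
$V(\F_p)$ is negligible. Pellet's formula
$\mu_n=(-1)^n\chi\circ\Delta$ on $\cM_n$ and \eqref{eq:restriction}
give the first estimate.

We next transfer this estimate to convolutions. Let $F=\alpha*\mu_e$,
with $\alpha$ a real function on $\cM_{n-e}$. Expanding one factor gives
\[
 \|F\|_{U^d}^K=\E_{a\in\cM_{n-e}}\alpha(a)\,
   \E_{b\in\cM_e}\E_h\,\mu_e(b)\prod_{\omega\ne0}F(ab+\omega\cdot h).
\]
Replace each $h_l$ by $h_l+au_l$, and average over $\deg u_l<e$. The
Gowers--Cauchy--Schwarz inequality in $b,u_1,\ldots,u_d$ yields
\begin{equation}\label{eq:convolution}
 \|F\|_{U^d}^K\le\E|\alpha|\cdot\|\mu_e\|_{U^d}\|F\|_\infty^{K-1}.
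\end{equation}

The function $\theta_D-\Lambda_\ell*1_D$ is $O(n)$ pointwise. Its mean
absolute value is $O(p^{-\ell/2})$, because proper prime powers
contribute $O(p^{\ell/2})$ to $\sum\Lambda_\ell=p^\ell$. Its norm is
thus negligible. Moreover,
\[
 \Lambda_\ell*1_D=\sum_{e=0}^{\ell}(\ell-e)\,\mu_e*1_{\ell-e}*1_D.
\]
Each convolution on the right is bounded by $3^n$. By
\eqref{eq:convolution}, the terms with $e>D$ have negligible norm. We
may therefore write $\theta_D-1=F^\sharp+F^\flat$, where
$\|F^\flat\|_{U^d}$ is negligible and
\[
 F^\sharp(f)=\sum_{\substack{g\mid f\\\deg g\le2D}}w(g),
 \qquad |w(g)|\le C^n.
\]
All divisors here are monic. For any monic $g$ of degree at most $n$,
\eqref{eq:typeI} and \eqref{eq:restriction} give
\begin{equation}\label{eq:sharp}
 |\E_fF^\sharp(f)\one_{g\mid f}|\le2np^{-D}+\|F^\flat\|_{U^d},
\end{equation}
which is negligible.

In $\|F^\sharp\|_{U^d}^K$, expand the factors with $\omega\ne0$ as sums
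over divisors $g_\omega$. For a tuple $\mathbf g=(g_\omega)$, put
\[
 P_{\mathbf g}(f)
 =\Pr\nolimits_h\bigl(g_\omega\mid f+\omega\cdot h
                     \text{ for all }\omega\ne0\bigr).
\]
Since $2DK\le n$, the $h_l$ are uniform modulo $\prod g_\omega$. The
conditions are $\F_p[x]$-linear in $(f,h)$. The polynomials $f$ for
which they can be satisfied thus form an ideal, generated by a divisor
$g^*$ of $\prod g_\omega$, and
$P_{\mathbf g}(f)=P_{\mathbf g}(0)\one_{g^*\mid f}$. By
\eqref{eq:sharp}, it remains only to prove that
$\sum_{\mathbf g}P_{\mathbf g}(0)\le C^n$.

Let $\tau(u)$ count the monic divisors of $u$ of degree at most $2D$.
Then $\tau(u)\le2^n$ for nonzero $u$ of degree less than $n$, and
$\tau(0)\le2p^{2D}$. Hence
\[
 \sum_{\mathbf g}P_{\mathbf g}(0)
 =\E_h\prod_{\omega\ne0}\tau(\omega\cdot h)
 \le2^{nK}\bigl(1+Kp^{-n}p^{2DK}\bigr)\le C^n.
\]
Thus $\|F^\sharp\|_{U^d}$ is negligible, which proves the second
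estimate.
\end{proof}

\section{A sieve of arbitrary order}\label{sec:sieve}

We return to the random polynomial \eqref{eq:model}. From now on put
\begin{equation}\label{eq:primes}
 z=N^{1/4},\qquad \cP=\{p\text{ prime}:z<p\le2z\}.
\end{equation}
When $n$ is large, the coefficient box is not approximately invariant
under small translations of all the coordinates. We use an exact
decomposition of the law of each coefficient in place of such an
invariance.

\begin{proposition}\label{prop:sieve}
Let $r\ge4$ be even, put $d=r-1$, and let $N$ be large in terms of $r$.
For each $p\in\cP$, let $F_p$ be a real function on the monic
polynomials of degree $n$ over $\F_p$, with $|F_p|\le L$ and
$\|F_p\|_{U^d}\le\eta$, where $L\ge1$. Then
\begin{equation}\label{eq:sieve}
 \Pr\Bigl(\sum_{p\in\cP}F_p(f)\ge\frac{|\cP|}2\Bigr)
 \ll_r L^r\bigl(|\cP|^{-r/2}+2^n\eta\bigr).
\end{equation}
\end{proposition}
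\begin{proof}
Expand the $r$th moment of the sum. There are $O_r(|\cP|^{r/2})$ tuples
of primes in which no prime occurs exactly once. By Markov's
inequality, it suffices to prove that
\begin{equation}\label{eq:mixed}
 \Bigl|\E F_p(f)\prod_{l=1}^dF_{q_l}(f)\Bigr|\le L^d2^n\eta
\end{equation}
whenever $q_1,\ldots,q_d\in\cP\setminus\{p\}$. The $q_l$ need not be
distinct.

Put $Y=\lceil4dz^2\rceil$ and $\epsilon=Y/N$, so that $\epsilon p\le1$
for large $N$. Let $b$ be uniform on the lowest $N-Y$ integers of
$[-H,H]$, and let $u_1,\ldots,u_d$ be uniform on $\{0,\ldots,p-1\}$,
all independently. The variable $b+\sum q_lu_l$ lies in $[-H,H]$ and
takes each value with probability at most $1/(N-Y)$. If $\nu_1$ is its
law, the uniform law is therefore $(1-\epsilon)\nu_1+\epsilon\nu_2$
for some probability measure $\nu_2$.

Sample each coefficient of $f$ from this mixture. Condition on the set
$S$ of positions using $\nu_2$, on the coefficients in those positions,
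and on all the variables $b$. Then
\[
 f=f_0+q_1U_1+\cdots+q_dU_d,
\]
where $f_0$ is fixed and the $U_l$ are independent polynomials,
supported outside $S$, with coefficients uniform on
$\{0,\ldots,p-1\}$. The factor $F_{q_l}(f)$ does not depend on $U_l$.
Apply Cauchy--Schwarz $d$ times, at the $l$th step duplicating $U_l$
and removing the factors $F_{q_l}$. The conditional expectation is at
most
\[
 L^d\Bigl(\E\prod_{\omega\in\{0,1\}^d}
   F_p\bigl(f_0+q_1U_1^{(\omega_1)}+\cdots+q_dU_d^{(\omega_d)}\bigr)
   \Bigr)^{1/2^d}
\]
in absolute value. Each $q_l$ is invertible modulo $p$. This expression
is therefore $L^d\|F_p|_W\|_{U^d}$ for an affine subspace $W$ of
codimension $|S|$, and it is at most $L^dp^{|S|}\eta$ by
\eqref{eq:restriction}. Finally
$\E p^{|S|}=(1-\epsilon+\epsilon p)^n\le2^n$, proving
\eqref{eq:mixed}.
\end{proof}

\section{Repeated factors modulo many primes}\label{sec:repeated}

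The quadratic character gives no information at a prime dividing the
discriminant. We show that such primes are unlikely to make up half of
$\cP$. The first step adapts Konyagin's argument on linear recurrent
sequences; compare \cite{Konyagin,BV}. For $\pi\in\F_p[x]$, write
$|\pi|=p^{\deg\pi}$.

\begin{lemma}\label{lem:mixing}
For each $s\ge1$ there is an integer $Q=Q(s)\ge1$ with the following
property. Let $N$ be large in terms of $s$, and let $n\ge N^{1/8}$.
Let $p_1,\ldots,p_s\in\cP$ be distinct, and let
$\pi_l\in\F_{p_l}[x]$ be monic irreducible polynomials of degree at
most $s$, different from $x$. If $n<N^s$, suppose also that no $\pi_l$
divides $x^Q-1$. Then
\[
 \Pr\bigl(\pi_l^2\text{ divides }f\bmod p_l\text{ for all }l\bigr)
 \le2\prod_l|\pi_l|^{-2}.
\]
\end{lemma}
\begin{proof}
Put $R=\prod_l\F_{p_l}[x]/(\pi_l^2)$ and $q=\prod_lp_l$. Then
$q\le N^{s/3}$ and $|R|\le N^{s^2}$. The element $x$ is a unit of $R$,
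and any $2s$ consecutive powers of $x$ generate $R$ additively. We
claim that every nonzero homomorphism $\xi:R\to q^{-1}\Z/\Z$ satisfies
\begin{equation}\label{eq:energy}
 \sum_{i<n}\min\bigl(1,N\|\xi(x^i)\|\bigr)^2\gg_sN^{1/9}.
\end{equation}
By \eqref{eq:char}, every nontrivial Fourier coefficient of the law of
$f$ in $R$ is then at most $1/|R|$ in modulus, and the lemma follows.

Among any $2s$ consecutive terms, one has $\|\xi(x^i)\|\ge1/q$. This
proves \eqref{eq:energy} when $n\ge N^s$. Otherwise put
$L=\lceil(\log N)^2\rceil$. It suffices to show that there is no $i_0$
with $\|\xi(x^{i_0+i})\|\le1/N$ for all $0\le i<L$.

Suppose there is. Define a $\overline\Q$-linear functional $\sigma$ on
polynomials of degree less than $L$ by letting $\sigma(x^i)$ be the
representative of $\xi(x^{i_0+i})$ in $[-1/N,1/N]$. Put $T=2s^2$. By
the pigeonhole principle there is a nonzero $u\in\Z[x]$ vanishing in
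$R$, with degree at most $T$ and coefficients bounded by $N^{1/2}$.
We may divide by a power of $x$ and assume $u(0)\ne0$. For
$0\le i<L-T$, the number $\sigma(x^iu)$ is an integer of modulus at
most $(T+1)N^{-1/2}$, and so is zero.

Choose a monic divisor $g\in\overline\Q[x]$ of $u$ of least degree such
that $\sigma(x^ig)=0$ for all $0\le i<L-T$. For a root $\alpha$ of $g$,
put $c_i=\sigma(x^ig/(x-\alpha))$. Then $c_i=\alpha^ic_0$ for
$0\le i\le L-T$, and $c_0\ne0$ by minimality. The roots of $u$ and the
numbers $\sigma(x^i)$ have logarithmic Weil height $O_s(\log N)$. Each
$c_i$ is obtained from these by $O_s(1)$ additions and multiplications,
so it too has height $O_s(\log N)$. Since $\alpha^{L-T}=c_{L-T}/c_0$,
the height of $\alpha$ is $O_s(1/\log N)$.

Now $\alpha\ne0$ has degree at most $T$. For large $N$, the theorems of
Northcott and Kronecker force it to be a root of unity. Choose $Q$ to
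be a common multiple of the orders of all roots of unity of degree at
most $T$. Then $g$ divides $(x^Q-1)^T$, and consequently
\[
 \xi\bigl(x^{i_0+i}(x^Q-1)^T\bigr)=0\qquad(0\le i<2s).
\]
As $x^Q-1$ is a unit of $R$, these elements generate $R$ additively.
This contradicts $\xi\ne0$.
\end{proof}

\begin{proposition}\label{prop:repeated}
Let $n$ and $N$ be large in terms of $k$. The probability that $f$ has
a monic irreducible factor $h$, of degree greater than $n-k$, whose
discriminant is divisible by at least half the primes in $\cP$ is
$O_k(N^{-k})$.
\end{proposition}
\begin{proof}
If $n<N^{1/8}$, then
\[
 \log|\disc h|\le n\log n+2n\log M(f)\ll N^{1/8}\log N.
\]
The logarithm of a product of half the primes in $\cP$ is
$\gg N^{1/4}$, so the event is empty. Assume $n\ge N^{1/8}$, and take
$s=4k$ and $Q=Q(s)$. Call a monic irreducible $\pi\in\F_p[x]$
\emph{admissible} if $\pi\ne x$ and, when $n<N^s$, also
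$\pi\nmid x^Q-1$.

Suppose the event occurs, and put $g=f/h$. The nonzero integer $h(0)$
divides the lowest nonzero coefficient of $f$, so it has at most four
prime factors in $\cP$. If $\zeta^Q=1$, then $h(\zeta)\ne0$ because
$\deg h>Q$. If $v<k$ is the multiplicity of $\zeta$ in $g$, then
$f^{(v)}(\zeta)=g^{(v)}(\zeta)h(\zeta)$ is nonzero, and its conjugates
are $O(n^{k+1}N)$. Taking norms gives
\[
 0<|\Res(h,x^Q-1)|\le(nN)^{O_k(1)}.
\]
When $n<N^s$, this resultant has $O_k(1)$ prime factors in $\cP$. In
either range of $n$, there are therefore at least $|\cP|/3$ primes
modulo which $f$ is divisible by the square of an admissible $\pi$.

Each coefficient lies in a given residue class modulo $p$ with
probability at most $2/p$. Hence
$\Pr(\pi^2\mid f)\le(2/p)^{2\deg\pi}$. The probability that any $\pi$
of degree greater than $s$ occurs is at most
\[
 |\cP|\sum_{e>s}(4/z)^e\ll_sz^{-s}.
\]
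Let $X$ count the primes in $\cP$ for which an admissible $\pi$ of
degree at most $s$ occurs. Since $\sum_\pi|\pi|^{-2}\le2/p$,
Lemma~\ref{lem:mixing} gives
\[
 \E\binom Xs\le2\binom{|\cP|}s(2/z)^s.
\]
Thus $\Pr(X\ge|\cP|/3)\ll_sz^{-s}=N^{-k}$, as required.
\end{proof}

\section{Large factors and the proof of the main theorem}\label{sec:completion}

For very large degree we use the following special case of
\cite[Theorems~1(a) and~6]{BKK}.

\begin{theorem}[Bary-Soroker, Koukoulopoulos and Kozma]\label{thm:BKK}
There are absolute constants $c_1>0$ and $n_1$ such that, for $H\ge17$
and $n\ge\max(n_1,(\log H)^3)$,
\[
 \Pr\bigl(f\text{ is irreducible and }G_f\supseteq A_n
            \bigm|a_0\ne0\bigr)\ge1-n^{-c_1}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Only the upper bound remains. Put
\[
 r=8(k^2+k+1),\quad d=r-1,\quad B=\max(1,k/c_1),\quad
 \delta=\min\bigl(2^{-d-2},\delta_0(B)/2\bigr).
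\]
We may assume that $N$, as well as $n$, is large in terms of $k$,
since the bound is trivial for bounded $N$.

Suppose that functions $F_p$ satisfy $|F_p|\ll_k\log N$ and the Gowers
norm bound of Proposition~\ref{prop:gowers}. As $p>N^{1/4}$, we may
take $2^n\eta\le N^{-cn/8}$ in Proposition~\ref{prop:sieve}. Since
$|\cP|\gg N^{1/4}/\log N$, we obtain
\begin{equation}\label{eq:test}
 \Pr\Bigl(\sum_{p\in\cP}F_p(f)\ge|\cP|/2\Bigr)\ll_kN^{-k^2-k}.
\end{equation}

We first show that, with probability $1-O_k(N^{-k})$,
\begin{equation}\label{eq:alternating}
 f=gh,\qquad\deg g<k,\qquad
 h\text{ is irreducible},\qquad G_h\supseteq A_{\deg h}.
\end{equation}
Suppose $n>N^B$. Outside an event of probability $N^{-k}$, we have
$f=x^vh$ with $v<k$ and $h(0)\ne0$. Conditionally on $v$,
Theorem~\ref{thm:BKK} applies to $h$, with error
$O(n^{-c_1})=O(N^{-k})$.

Suppose instead that $n\le N^B$. Let $\cD$ be the set of integers
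$D\in[\delta n,2\delta n]$ for which $n-D$ is prime. The prime number
theorem gives $|\cD|\gg_kn/\log n$. For $p\in\cP$, put
\[
 F_p=1-\frac1{|\cD|}\sum_{D\in\cD}\theta_D.
\]
The $\theta_D$ have disjoint supports, so
$|F_p|\ll_k\log n\ll_k\log N$. Proposition~\ref{prop:gowers} and the
triangle inequality allow us to apply \eqref{eq:test}. If every
$\theta_D(f)$ vanished for every $p\in\cP$, the sum there would equal
$|\cP|$. Hence, with probability $1-O_k(N^{-k})$, some reduction of $f$
has an irreducible factor of prime degree
\[
 \ell\in[(1-2\delta)n,(1-\delta)n].
\]
This factor is simple because $\ell>n/2$. By Hensel's lemma it lifts to
an irreducible factor of $f$ over $\Q_p$, which divides a monic
irreducible factor $h$ over $\Q$. A decomposition group has an orbit of
size $\ell$, so $G_h$ contains an element of order $\ell$. Since
$\ell>\deg h/2$, this element is an $\ell$-cycle and $G_h$ is primitive.

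The cofactor $g=f/h$ has degree at most $2\delta n$. By
Proposition~\ref{prop:medium} and Lemma~\ref{lem:bounded}, we may
discard an event of probability $O_k(N^{-k})$ and assume that all
irreducible factors of $g$ have degree less than $2k$, and that $g$ has
no divisor of degree in $[k,3k)$. Multiplying these factors one at a
time shows that $\deg g<k$. In particular $\ell\le\deg h-3$. By
Jordan's theorem, a primitive group containing a cycle of prime length
with at least three fixed points contains the alternating group. This
proves \eqref{eq:alternating}.

It remains to bound the probability that \eqref{eq:alternating} holds
and $\disc h$ is a square. By Proposition~\ref{prop:repeated}, we may
assume that at least half the primes in $\cP$ do not divide $\disc h$.
The roots of $g$ have modulus at most $N$, so there are $O_k(N^{k^2})$
possibilities for $g$. Fix one, and define, for $\phi$ monic of degree
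$n$ over $\F_p$,
\[
 F_p(\phi)=\begin{cases}
  \chi(\disc(\phi/g)),&g\mid\phi\text{ in }\F_p[x],\\
  0,&\text{otherwise}.
 \end{cases}
\]
Multiplication by $g$ identifies $\cM_{n-\deg g}$ with an affine
subspace of $\cM_n$, and $F_p$ is the extension by zero of
$\pm\mu_{n-\deg g}$. By \eqref{eq:restriction} and
Proposition~\ref{prop:gowers}, with $c$ replaced by $c/2$, the estimate
\eqref{eq:test} applies. For the polynomials being counted, $F_p(f)$
is always $0$ or $1$, and it is $1$ for at least half the primes. Their
probability is thus $O_k(N^{-k^2-k})$. Summing over $g$ proves
\eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
A polynomial of degree $n$ is $1$-generic exactly when its group is
$S_n$. Theorem~\ref{thm:main} therefore covers $n\ge n_0(1)$. For each
of the finitely many degrees $3\le n<n_0(1)$, use the bound $O_n(1/H)$
of \cite[Theorem~1]{Bhargava}.
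\end{proof}

\section{Prescribed coefficients and the leading term}\label{sec:prescribed}

Conditioning on one coefficient multiplies a probability by at most
$N$. Because the exponent in Theorem~\ref{thm:main} is arbitrary, we
can afford this loss a bounded number of times, without any hypothesis
on the geometry of the resulting slice.

\begin{proof}[Proof of Theorem~\ref{thm:prescribed}]
By Theorem~\ref{thm:main},
\[
 \Pr\nolimits_J\bigl(f\text{ is not $(k+m)$-generic}\bigr)
 \ll_{m,k}N^mN^{-k-m}=N^{-k}.
\]
A $(k+m)$-generic polynomial with $G_f\ne S_n$ has a monic divisor $g$
of degree between $1$ and $k+m-1$, and $g(0)\ne0$ because $b_0\ne0$.
By Lemma~\ref{lem:bounded}, divisors of degree at least two contribute
$O_{m,k}(N^{-2}n^{-1/2})$. The same bound covers the event
$f(1)=f(-1)=0$.

Integer roots of modulus at least $6$ contribute
$O_m(N^{-1}2^{-n/2})$, again by Lemma~\ref{lem:bounded}. If
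$f(\rho)=0$ for an integer $\rho$ with $2\le|\rho|\le5$, then each
$a_i$ is determined modulo $\rho$ by the lower coefficients, and the
highest free coefficient is determined exactly. This has probability
at most $N^{-1}(2/3)^{n-m-1}$. Both contributions are absorbed by the
$o(1)$ in \eqref{eq:prescribed}.

It remains to consider the roots $\pm1$. Put $s=n-|J|$ and
$\sigma^2=H(H+1)/3$. Each of $f(1)$ and $f(-1)$ is a sum of $s$
independent variables uniform on $\Z\cap[-H,H]$, shifted by an integer
of size $O_m(H)=o(\sigma\sqrt s)$. In the Fourier inversion formula for
the probability of the value zero, substitute
$\theta=u/(\sigma\sqrt s)$. The summands are symmetric, with variance
$\sigma^2$ and fourth moment $O(\sigma^4)$. The integrand therefore
tends to $e^{-2\pi^2u^2}$ on compact sets, uniformly in $H$, and
\eqref{eq:char} controls the tails uniformly. Thus, for either sign,
\[
 \Pr\nolimits_J(f(\pm1)=0)=\frac{1+o(1)}{\sigma\sqrt{2\pi n}}.
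\]
Adding the two probabilities proves \eqref{eq:prescribed}. For the
last assertion, choose $k$ with $(k-1)\epsilon>1/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:strong}]
An irreducible $k$-generic polynomial has group $S_n$, which gives (a).
For (b), the event $a_0=0$ contributes $1/(2H+1)$. For each other value
of $a_0$, apply Theorem~\ref{thm:prescribed} with $J=\{0\}$ and $k=2$.
\end{proof}

\end{document}
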